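\documentclass[a4paper,11pt,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[left=3.3cm,right=3.3cm,top=35mm,bottom=35mm]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb C}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IN}{\mathbb N}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\ko}{\mathcal O}
\newcommand{\kj}{\mathcal J}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
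\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Val}{Val}
\DeclareMathOperator{\Pic}{Pic}

\title{\texorpdfstring{$2K_X+(n+2)^3L$}{2K+(n+2)\^{}3 L} is very ample on polarised \texorpdfstring{$n$}{n}-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that $2K_X+mL$ is very ample for every ample line bundle $L$ on a smooth complex projective variety $X$ of dimension $n$ and every $m\geq(n+2)^3$. The bounds of Siu and Demailly for this problem are exponential in $n$.

The method also generates higher jets, and it gives a polynomial bound in Fujita's very ampleness conjecture as soon as a fixed, arbitrarily small multiple of $K_X$ is added.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Bombieri \cite{Bom73} proved that $5K_X$ is very ample on the canonical model of a surface of general type, and Liu and Rollenske \cite{LR26} have recently shown that five times the Cartier index suffices on every stable log surface. Five is the value suggested by Fujita's conjecture \cite{Fuj87}: if $L$ is ample on a smooth projective variety $X$ of dimension $n$, then $K_X+mL$ should be globally generated for $m\geq n+1$ and very ample for $m\geq n+2$. For smooth surfaces this is due to Reider \cite{Rei88}. After successive improvements of the quadratic bound of Angehrn and Siu \cite{AS95} (see \cite{Han26} and the references there), the first half of the conjecture was proved in \cite{OAI26}. The second half is open for every $n\geq3$, even if $n+2$ is replaced by an unspecified function of $n$.

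Effective very ampleness is known only with a larger coefficient of $K_X$. If this coefficient may grow with $n$, then global generation and Castelnuovo--Mumford regularity are enough; for instance, $(n+3)K_X+(n+2)^2L$ is very ample (compare \cite{Kol93}, \cite[Example~1.8.23]{Laz04} and \cite{Mur24}). Keeping it fixed is much harder. Demailly \cite{Dem93} proved that $2K_X+12n^nL$ is very ample, Siu \cite{Siu96} found an algebraic argument with an exponential bound, and Demailly \cite{Dem96} refined it to the very ampleness of $2K_X+mL$ for
\[
 m\geq 2+\binom{3n+1}{n}.
\]
This number grows roughly like $(27/4)^n$, and we know of no better published bound. We prove that a cubic polynomial suffices.

\begin{mainthm}\label{thm: A}
Let $X$ be a smooth complex projective variety of dimension $n$, let $L$ be an ample and $P$ a nef line bundle on $X$. Then $2K_X+mL+P$ is very ample for every integer $m\geq(n+2)^3$.
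\end{mainthm}

By Nadel vanishing, the task is to find a $\IQ$-divisor of large multiplicity at given points whose non-klt locus is finite. We do not cut down non-klt centres one at a time. Instead we attach to an ample $\IQ$-divisor $B$, close to $K_X+mL$, and to a valuation $v$ the number
\[
 \beta(v)=A(v)+\log\Bigl(\liminf_{k\to\infty}\frac1{k^n}\sum_i e^{-v(s_i)/k}\Bigr),
\]
where $A(v)$ is the log discrepancy and $(s_i)$ is a basis of $H^0(X,kB)$ adapted to $v$. Up to normalisation, this is the functional that Han and Li \cite{HL24} use to study optimal degenerations of Fano varieties, following Dervan and Sz\'ekelyhidi \cite{DS20}. A version in finite degree, analysed through its first variation at a minimiser, is the main tool of \cite{OAI26}. To separate tangent vectors we need a gap of definite size between the values of $\beta$ on centres of different dimensions. Theorem~\ref{thm: criterion} converts such a gap into a divisor with small non-klt locus.

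The main new ingredient is Theorem~\ref{thm: estimate}, a lower bound for $\beta(v)$ that depends only on the dimension of the centre of $v$. It is proved by looking at a valuation for which the bound is closest to failing. For that valuation the required gaps exist automatically, so we obtain sections of roughly $2K_X+mL$ which form a system of parameters at the centre and vanish there to high order. A correlation inequality shows that monomials in these sections account for a fixed proportion of the local ring, and the inequality of de Fernex, Ein and Musta\c t\u a \cite{dFEM04} does the rest. The idea of feeding sections of adjoint bundles back into the construction goes back to \cite{Dem93, Siu96}.

The same estimate applies to higher jets.

\begin{mainthm}\label{thm: B}
In the situation of Theorem~\ref{thm: A}, let $x_1,\dots,x_r\in X$ be distinct points and $p_1,\dots,p_r\geq0$ integers. If
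\[
 m\geq(n+2)^3+60\sum_{j=1}^r\Bigl(1+\frac{p_j}{n}\Bigr)^n,
\]
then $2K_X+mL+P$ simultaneously generates $p_j$-jets at the points $x_j$.
\end{mainthm}

In particular $m\geq(n+2)^3+60e^p$ suffices for $p$-jets at one point; the corresponding bound in \cite{Dem96} is $2+\binom{3n+2p-1}{n}$. Moreover, only a small part of the second copy of $K_X$ is needed to get a polynomial bound.

\begin{mainthm}\label{thm: C}
Let $X$ and $L$ be as in Theorem~\ref{thm: A}, let $0<\delta\leq1$ be rational and let $m\geq(4n)^{1+2/\delta}$ be an integer. If $M$ is a line bundle such that $M-\delta K_X-mL$ is nef, then $K_X+M$ is very ample.
\end{mainthm}

We do not reach the case $\delta=0$, which would be a weak form of Fujita's conjecture: our main estimate is false without a multiple of $K_X$ (Remark~\ref{rem: Miranda}). Nor do we expect the exponent three to be optimal. Projective space only shows that $m\geq2n+3$ is necessary in Theorem~\ref{thm: A}, and for $L=K_X$ the regularity argument above already gives a quadratic bound. In Section~\ref{sec: slc} we observe that on semi-log-canonical surfaces one copy of $K_X$ is not enough, so the theorem of \cite{LR26} does not extend to arbitrary polarisations.

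\subsection*{AI use disclosure} This paper was written by the AI system Claude.

\section{Preliminaries}
We work over $\IC$. Until Section~\ref{sec: slc}, $X$ is a smooth connected projective variety of dimension $n\geq1$ and $L$ is an ample divisor on $X$. Our reference for positivity and multiplier ideals is \cite{Laz04}. Recall that $K_X+(n+1)L$ is nef by Mori's cone theorem.

\subsection{Valuations and multiplier ideals}
A \emph{divisorial valuation} is a valuation $v=c\cdot\ord_E$, where $c>0$ is real and $E$ is a prime divisor on a smooth birational model $Y\to X$. Its \emph{log discrepancy} is $A(v)=c(1+\ord_EK_{Y/X})$, its \emph{centre} is the image of $E$ in $X$, and $d(v)$ denotes the dimension of the centre. Let $\Val$ be the set of all divisorial valuations together with the trivial valuation, which has centre $X$ and log discrepancy $0$.

For an effective $\IQ$-divisor $D$ we write $\kj(D)$ for the multiplier ideal and $\Nklt(D)$ for its zero locus. Every divisorial valuation satisfies
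\begin{equation}\label{eq: multiplier}
 v(\kj(D))>v(D)-A(v),
\end{equation}
and likewise for the multiplier ideals of ideals. By Nadel's theorem \cite[Theorem~9.4.8]{Laz04}, if $H$ is an integral divisor and $H-K_X-D$ is ample, then
\begin{equation}\label{eq: Nadel}
 H^0(X,H)\longrightarrow H^0\bigl(X,\ko_X(H)\otimes\ko_X/\kj(D)\bigr)\quad\text{is surjective.}
\end{equation}

For a graded sequence $\fc_\bullet$ of nonzero ideals put $v(\fc_\bullet)=\lim v(\fc_l)/l=\inf v(\fc_l)/l$. The convergence is uniform in the following standard sense; compare \cite[Section~2]{JM12}.

\begin{lem}\label{lem: uniform}
For every $\varepsilon>0$ there is an integer $q\geq2$ such that every divisorial valuation satisfies $v(\fc_q)/q\leq v(\fc_\bullet)+\varepsilon A(v)$.
\end{lem}
\begin{proof}
Fix an integer $p\geq1/\varepsilon$ and choose $q\geq 2$ such that $J=\kj(\frac pq\cdot\fc_q)$ is the asymptotic multiplier ideal $\kj(p\cdot\fc_\bullet)$. Subadditivity \cite[Section~11.2]{Laz04} gives $\fc_{pl}\subset J^l$ for all $l$. Hence $p\,v(\fc_\bullet)\geq v(J)>\frac pqv(\fc_q)-A(v)$.
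\end{proof}

\subsection{Global generation away from the non-klt locus}
Put
\[
 c_n=\binom{n+1}{2}+2.
\]
We need the theorem of Angehrn and Siu in the presence of an arbitrary boundary.

\begin{prop}\label{prop: AS}
Let $D$ be an effective $\IQ$-divisor and $H$ an integral divisor such that $H-K_X-D-c_nL$ is nef. Then $\ko_X(H)\otimes\kj(D)$ is globally generated at every point $x\notin\Nklt(D)$.
\end{prop}
\begin{proof}
We use Koll\'ar's formulation \cite[Theorem~6.4]{Kol97}. Let $(Y,\Delta)$ be a projective klt pair of dimension $n$, let $y\in Y$, and let $\Lambda$ be a nef and big Cartier divisor with $\Lambda^{\dim Z}\cdot Z>\binom{n+1}{2}^{\dim Z}$ for every positive-dimensional irreducible subvariety $Z$ through $y$. Then there is an effective $\IQ$-divisor $G\equiv\Lambda$ such that $y$ is an isolated point of the non-klt locus of $(Y,\Delta+G)$.

The fractional part $\{D\}$ agrees with $D$ near $x$. Let $f\colon Y\to X$ be a $\IQ$-factorial dlt blow-up of $(X,\{D\})$ \cite[Theorem~10.4]{Fuj11}, and let $\Delta$ be the strict transform of $\{D\}$. Then $(Y,\Delta)$ is klt. Over a neighbourhood of $x$ the morphism $f$ extracts no divisor, so it is an isomorphism there because $X$ is smooth. Applying the result just quoted to $\Lambda=(c_n-1)f^*L$ and pushing forward, we find an effective $\IQ$-divisor $G\equiv(c_n-1)L$ on $X$ such that $x$ is an isolated point of $\Nklt(D+G)$.

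By \eqref{eq: Nadel} there is a section of $H$ which does not vanish at $x$ and lies in $\kj(D+G)\subset\kj(D)$ on $X\setminus\{x\}$. Since $\kj(D)$ is trivial at $x$, it is a section of $\ko_X(H)\otimes\kj(D)$.
\end{proof}

\subsection{The exponential functional}\label{sec: functional}
Fix an ample $\IQ$-divisor $B$. The letter $k$ runs through the positive integers for which $kB$ is integral, and $V_k=H^0(X,kB)$.

A \emph{weight} is a function $w=\min(w_1,\dots,w_r)$ with $w_j\in\Val$, evaluated on sections or on effective $\IQ$-divisors. It satisfies $w(ss')\geq w(s)+w(s')$ and defines a filtration $F^t_wV_k=\{s\in V_k\mid w(s)\geq t\}$ by linear subspaces. Put
\begin{equation}\label{eq: Zk}
 Z_k(w)=\int_0^\infty\dim\bigl(V_k/F^{kt}_wV_k\bigr)\,e^{-t}\,dt=\min_{(s_i)}\sum_ie^{-w(s_i)/k},
\end{equation}
where the minimum is over all bases of $V_k$. The two expressions agree because at least $\dim(V_k/F_w^{kt}V_k)$ elements of any basis have $w(s_i)<kt$, with equality for all $t$ if the basis is adapted to the filtration. For a weight $w$ and for $v\in\Val$ we define
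\[
 Z(w)=\liminf_{k\to\infty}\frac{Z_k(w)}{k^n},\qquad\beta(v)=A(v)+\log Z(v).
\]
For the trivial valuation, $Z=B^n/n!$.

\begin{lem}\label{lem: basic}
\begin{enumerate}
\item[$(i)$] The function $\beta$ is bounded below on $\Val$. In particular $Z(w)>0$ for every weight $w$.
\item[$(ii)$] If $w=\min_j(a_j\ord_{x_j})$ for points $x_j\in X$ and real numbers $a_j>0$, then $Z(w)\leq\sum_ja_j^{-n}$.
\end{enumerate}
\end{lem}
\begin{proof}
$(i)$ There is a constant $C$ with $\mult_xD\leq C$ for all $x\in X$ and all effective $D\sim_\IQ B$. Since $\lct_x(D)\geq1/\mult_xD$, we have $v(s)\leq CkA(v)$ for all $0\neq s\in V_k$ and all $v\in\Val$.

Let $v$ be divisorial and put $\rho=1/(1+CA(v))<1$. For large $k$ let $l\leq\rho k$ be maximal with $lB$ integral, and choose $s_0\in V_{k-l}$ with $v(s_0)=0$. Every nonzero element of $s_0V_l\subset V_k$ has $v<k$, so $\dim(V_k/F_v^{kt}V_k)\geq\dim V_l$ for $t\geq1$. Therefore $Z(v)\geq e^{-1}\rho^nB^n/n!$, that is,
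\[
 \beta(v)\geq A(v)-n\log\bigl(1+CA(v)\bigr)-1+\log\frac{B^n}{n!}.
\]
The right-hand side is bounded below for $A(v)\geq0$. The last assertion follows from $Z(\min_jw_j)\geq Z(w_1)$.

$(ii)$ Counting Taylor coefficients gives $\dim(V_k/F_w^{kt}V_k)\leq\sum_j(kt/a_j+n)^n/n!$, and $\int_0^\infty t^ne^{-t}dt=n!$.
\end{proof}

\section{Divisors with small non-klt locus}
We keep the notation of Section~\ref{sec: functional}. The aim of this section is the following criterion.

\begin{thm}\label{thm: criterion}
Let $w$ be a weight, let $T>0$ and $1\leq j\leq n$, and assume that
\begin{equation}\label{eq: gap}
 \beta(v)>T+\log Z(w)\qquad\text{for all $v\in\Val$ with $d(v)\geq j$.}
\end{equation}
Then for every $0<T'<T$ there is an effective $\IQ$-divisor $D\sim_\IQ B$ with
\[
 w(D)\geq T'\quad\text{and}\quad\dim\Nklt(D)<j.
\]
\end{thm}

The divisor will come from a general section in $F^{kT'}_wV_k$. To measure its singularities we define, for a divisorial valuation $v$ and $t\geq0$,
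\[
 \sigma_v(t)=\inf\Bigl\{\frac{v(s)}{k}\Bigm|k\geq1,\ 0\neq s\in F_w^{kt}V_k\Bigr\}\in[0,\infty].
\]
Supporting lines of such functions are a familiar device in K-stability; compare the log canonical slope in \cite{XZ20}.

\begin{lem}\label{lem: sigma}
Assume \eqref{eq: gap}. Then $F_w^{kT}V_k\neq0$ for some $k$, and every divisorial valuation $v$ with $d(v)\geq j$ satisfies
\[
 \sigma_v(t)\leq\frac tT\,A(v)\qquad\text{for }0\leq t\leq T.
\]
\end{lem}
\begin{proof}
Condition \eqref{eq: gap} for the trivial valuation gives a number $T_1>T$ with $Z(w)<e^{-T_1}B^n/n!$. If $F_w^{kT_1}V_k$ were zero for all $k$, then \eqref{eq: Zk} would give $Z(w)\geq e^{-T_1}B^n/n!$. So it is nonzero for some $k$, and $\sigma_v$ is finite on $[0,T_1]$.

The function $\sigma_v$ is non-decreasing, and $\sigma_v(0)=0$ because $B$ is ample. It is also convex. Indeed, multiplying suitable powers of two sections shows
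\[
 \sigma_v\bigl(\alpha t+(1-\alpha)t'\bigr)\leq\alpha\sigma_v(t)+(1-\alpha)\sigma_v(t')
\]
for rational $\alpha\in[0,1]$, and monotonicity extends this to real $\alpha$. It is therefore enough to prove $\sigma_v(T)<A(v)$.

Suppose that $\sigma_v(T)\geq A(v)$. As $T$ is an interior point of $[0,T_1]$, there is a real number $c$ with $\sigma_v(t)\geq\sigma_v(T)+c(t-T)$ for all $t\geq0$, and taking $t=0$ shows $c>0$. Replacing $v$ by $v/c$ divides both $\sigma_v$ and $A(v)$ by $c$ and does not change $d(v)$, so we may assume $c=1$. Then every nonzero $s\in V_k$ satisfies
\[
 \frac{v(s)}{k}\geq\sigma_v\Bigl(\frac{w(s)}{k}\Bigr)\geq A(v)-T+\frac{w(s)}{k}.
\]
Applying this to a basis adapted to $w$ and using \eqref{eq: Zk}, we get $Z_k(v)\leq e^{T-A(v)}Z_k(w)$ for all $k$. Hence $\beta(v)\leq T+\log Z(w)$, contradicting \eqref{eq: gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: criterion}]
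Let $\fb_k$ be the base ideal of the linear system $F_w^{kT'}V_k$. By Lemma~\ref{lem: sigma} there is $k_0$ with $\fb_{k_0}\neq0$. The ideals $\fc_l=\fb_{k_0l}$ form a graded sequence with $v(\fc_\bullet)=k_0\sigma_v(T')$. Choose $\varepsilon>0$ with $T'/T+\varepsilon<1$, let $q$ be as in Lemma~\ref{lem: uniform} and put $k=k_0q$. Then
\[
 \frac{v(\fb_k)}{k}\leq\sigma_v(T')+\varepsilon A(v)<A(v)
\]
for every divisorial valuation with $d(v)\geq j$. Thus the zero locus of $\kj(\frac1k\cdot\fb_k)$ has dimension less than $j$. For a general $s\in F_w^{kT'}V_k$ the divisor $D=\frac1k\operatorname{div}(s)$ has the same multiplier ideal \cite[Proposition~9.2.26]{Laz04}, and $w(D)\geq T'$.
\end{proof}

\section{The lower bound for the functional}
Throughout this section, $B$ is an ample $\IQ$-divisor, $H$ is a nef integral divisor, and $\theta>0$ and $\mu>en$ are rational numbers such that
\begin{equation}\label{eq: data}
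 H-K_X-B-c_nL\quad\text{and}\quad B-\theta H-\mu L\quad\text{are nef.}
\end{equation}
The first condition will allow us to produce sections of $H$ from divisors in the class of $B$, and the second to produce sections of multiples of $B$ from sections of $H$. The case to keep in mind is $B\approx K_X+2\mu L$, $H\approx2B$ and $\theta=1/2$. Put
\begin{equation}\label{eq: gamma}
 g(d)=n-d+\log\frac{\mu^d}{d!},\qquad\gamma=\Bigl(1-\Bigl(\frac{en}{\mu}\Bigr)^\theta\Bigr)^n.
\end{equation}

\begin{thm}\label{thm: estimate}
Under these assumptions, $\beta(v)\geq g(d(v))+\log\gamma$ for every $v\in\Val$.
\end{thm}

We first estimate $\beta(v)$ when a system of parameters of high order is available at the centre of $v$. In the next two subsections, $v$ is a divisorial valuation with centre $W$ of dimension $d$ and codimension $N=n-d\geq1$, and $(R,\fm)$ is the local ring of $X$ at the generic point of $W$. We write $\ell$ for the length of an $R$-module and put $\fa_\tau=\{f\in R\mid v(f)\geq\tau\}$. This ideal is $\fm$-primary for $\tau>0$ and equal to $R$ for $\tau\leq0$.

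\subsection{Counting in the local ring}
For an ideal $I\subset R$ define
\[
 h_k(I)=\int_0^\infty\ell\bigl(R/(I+\fa_{kt})\bigr)\,e^{-t}\,dt.
\]
The integral is finite because the length grows at most polynomially in $t$.

\begin{lem}\label{lem: dFEM}
We have $h_k(0)\geq k^Ne^{N-A(v)}$.
\end{lem}
\begin{proof}
The Samuel multiplicity of an $\fm$-primary ideal $\fa\subset R$ is at least $N^N/\lct(\fa)^N$ by \cite{dFEM04} (see also \cite{dF06}), and at most $N!\,\ell(R/\fa)$ by Lech's inequality \cite{Lec60}. Since $\lct(\fa_\tau)\leq A(v)/\tau$, this gives
\[
 \ell(R/\fa_\tau)\geq\frac{1}{N!}\Bigl(\frac{N\tau}{A(v)}\Bigr)^N\quad\text{for }\tau>0,\qquad\text{hence}\qquad h_k(0)\geq k^N\Bigl(\frac{N}{A(v)}\Bigr)^N.
\]
We conclude by $\log y\geq1-1/y$ with $y=N/A(v)$.
\end{proof}

Now let $s_1,\dots,s_N\in\fm$ and $\fs=(s_1,\dots,s_N)$. Order $\IN^N$ first by total degree $|a|$ and then lexicographically, and put
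\[
 I_a=(s^{a'}\mid a'\geq a),\qquad I_a^+=(s^{a'}\mid a'>a).
\]
Thus $I_a=(s^a)+I_a^+$, and the ideals $I_a$ form a descending chain which starts at $R$ and passes through all powers of $\fs$. The order is compatible with addition, so $s_iI_a\subset I_{a+\mathbf e_i}$ and $s_iI_a^+\subset I_{a+\mathbf e_i}^+$, where $\mathbf e_i$ is the $i$-th unit vector.

\begin{lem}\label{lem: Harris}
Let $\lambda>0$ and assume that $v(s_i)\geq i\lambda$ for $i=1,\dots,N$. Then for every integer $b\geq1$,
\[
 h_k(\fs^b)\geq\bigl(1-e^{-\lambda b/k}\bigr)^N\,h_k(0).
\]
\end{lem}
\begin{proof}
For $a\in\IN^N$ and $\tau\in\mathbb R$ consider the module
\[
 Q_{a,\tau}=(I_a+\fa_\tau)/(I_a^++\fa_\tau).
\]
It is generated by $s^a$ and vanishes for $\tau\leq0$. Put $u_a=\int_{\mathbb R}\ell(Q_{a,kt})e^{-t}dt$. By additivity of length and monotone convergence,
\begin{equation}\label{eq: sums}
 \sum_{|a|<b}u_a=h_k(\fs^b),\qquad\sum_{a}u_a=h_k(0).
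\end{equation}
Multiplication by $s_i$ induces a surjection $Q_{a,\tau}\to Q_{a+\mathbf e_i,\tau+i\lambda}$ for every $\tau$. Shifting the variable of integration, we obtain
\begin{equation}\label{eq: decay}
 u_{a+\mathbf e_i}\leq q_i\,u_a,\qquad q_i=e^{-i\lambda/k}.
\end{equation}

Let $\xi_1,\dots,\xi_N$ be independent exponential random variables of mean one, and put $G_i=\lfloor k\xi_i/(i\lambda)\rfloor$ and $G=(G_1,\dots,G_N)$. Then $\Pr[G=a]=\prod_i(1-q_i)q_i^{a_i}$. By \eqref{eq: decay}, the bounded function $\varphi(a)=u_a/\Pr[G=a]$ is non-increasing in each variable, and so is the indicator function $\psi$ of the set $\{|a|<b\}$. Harris's inequality \cite{Har60} says that two such functions of independent random variables satisfy $\IE[\varphi\psi]\geq\IE[\varphi]\,\IE[\psi]$; it follows from Chebyshev's sum inequality by induction on $N$. In view of \eqref{eq: sums} this reads
\[
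 h_k(\fs^b)\geq h_k(0)\cdot\Pr\bigl[|G|<b\bigr]\geq h_k(0)\cdot\Pr\Bigl[\sum_{i=1}^N\frac{\xi_i}{i}<\frac{\lambda b}{k}\Bigr].
\]
Finally, $\Pr[\sum_{i\leq N}\xi_i/i<y]=(1-e^{-y})^N$ for $y\geq0$. This is R\'enyi's description of the maximum of $N$ exponential variables \cite{Ren53}, and it follows by induction from
\[
 \int_0^yNe^{-Nt}\bigl(1-e^{t-y}\bigr)^{N-1}dt=(1-e^{-y})^N.\qedhere
\]
\end{proof}

\subsection{From the local ring to global sections}
We regard sections of line bundles as elements of $R$ by choosing trivialisations at the generic point of $W$.

\begin{prop}\label{prop: global}
Let $\lambda>0$, and assume that there are sections $s_1,\dots,s_N\in H^0(X,H)$ which generate an $\fm$-primary ideal $\fs\subset R$ and satisfy $v(s_i)\geq i\lambda$. Then
\[
 \beta(v)\geq g(d)+N\log\bigl(1-e^{-\theta\lambda}\bigr).
\]
\end{prop}
\begin{proof}
Put $b=\lceil\theta k\rceil$. We claim that
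\begin{equation}\label{eq: count}
 \dim\bigl(V_k/F_v^{kt}V_k\bigr)\geq\Bigl(\frac{\mu^d}{d!}-o(1)\Bigr)k^d\cdot\ell\bigl(R/(\fs^b+\fa_{kt})\bigr)
\end{equation}
as $k\to\infty$, uniformly in $t$. Granting this, we integrate against $e^{-t}$ and apply Lemmas~\ref{lem: Harris} and~\ref{lem: dFEM}. Since $b/k\geq\theta$, we get
\[
 Z(v)\geq\frac{\mu^d}{d!}\bigl(1-e^{-\theta\lambda}\bigr)^Ne^{N-A(v)},
\]
which is the assertion.

To prove \eqref{eq: count}, choose a chain of ideals $R=J_1\supset\dots\supset J_{r+1}=\fs$ with quotients of length one. For a sufficiently large integer $k_0$ there are sections $f_j\in H^0(X,k_0L)$ with $J_j=(f_j)+J_{j+1}$. Because $s^a\fs\subset I_a^+$, the ideals
\[
 I_a^++s^aJ_j+\fa_{kt}\qquad(|a|<b,\ 1\leq j\leq r+1)
\]
form a descending chain from $R$ to $\fs^b+\fa_{kt}$. The quotient at the step $(a,j)$ is generated by $s^af_j$ and killed by $\fm$. Hence exactly $\ell(R/(\fs^b+\fa_{kt}))$ of these quotients are nonzero, and each of them is isomorphic to the function field $\IC(W)$.

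For every step $(a,j)$ with nonzero quotient, choose a maximal set of sections
\[
 u\in H^0\bigl(X,kB-|a|H-k_0L\bigr)
\]
whose restrictions to $W$ are linearly independent over $\IC$. All the products $us^af_j\in V_k$ obtained in this way are linearly independent modulo $\fa_{kt}$. Indeed, a nontrivial linear combination has nonzero image in the quotient belonging to the first step that occurs in it.

It remains to count the sections $u$. As $|a|<\theta k$, the integral divisor
\[
 P_a=kB-|a|H-\lfloor\mu k\rfloor L=k(B-\theta H-\mu L)+(\theta k-|a|)H+\bigl(\mu k-\lfloor\mu k\rfloor\bigr)L
\]
is nef by \eqref{eq: data}. By Kodaira vanishing and Castelnuovo--Mumford regularity there is an integer $k_1$ such that $k_1L+P$ is globally generated for every nef integral divisor $P$. Multiplying $H^0(X,(\lfloor\mu k\rfloor-k_0-k_1)L)$ by a section of $k_1L+P_a$ that does not vanish identically on $W$, we see that for large $k$ the number of sections $u$ is at least
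\[
 h^0\bigl(W,(\lfloor\mu k\rfloor-k_0-k_1)L|_W\bigr)=\Bigl(\frac{\mu^d\,(L^d\cdot W)}{d!}+o(1)\Bigr)k^d.
\]
This bound is independent of $a$, $j$ and $t$, and $L^d\cdot W\geq1$. So \eqref{eq: count} holds.
\end{proof}

\subsection{An almost extremal valuation}
We now show that the sections required in Proposition~\ref{prop: global} exist for those valuations where Theorem~\ref{thm: estimate} is closest to failing. Their orders play the role of the successive minima of \cite{AI20}.

\begin{proof}[Proof of Theorem~\ref{thm: estimate}]
Put $\lambda=\log(\mu/(en))>0$, so that $\gamma=(1-e^{-\theta\lambda})^n$ and
\begin{equation}\label{eq: increments}
 g(d+1)-g(d)=\log\frac{\mu}{e(d+1)}\geq\lambda\qquad\text{for }0\leq d<n.
\end{equation}
By Lemma~\ref{lem: basic}$(i)$ the number
\[
 \kappa=\inf_{v\in\Val}\bigl(\beta(v)-g(d(v))\bigr)
\]
is finite. Fix $0<\varepsilon<\lambda/2$ and choose $v\in\Val$ with $\beta(v)-g(d)<\kappa+\varepsilon$, where $d=d(v)$. We will show that
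\begin{equation}\label{eq: goal}
 \beta(v)-g(d)\geq n\log\bigl(1-e^{-\theta(\lambda-2\varepsilon)}\bigr).
\end{equation}
Letting $\varepsilon\to0$ then gives $\kappa\geq\log\gamma$, as desired.

If $v$ is trivial, then $\beta(v)=\log(B^n/n!)\geq g(n)$ because $B-\mu L$ is nef, and \eqref{eq: goal} holds. So let $v$ be divisorial, with centre $W$ of codimension $N$, and let $1\leq i\leq N$. By \eqref{eq: increments} and the choice of $v$, every $v'\in\Val$ with $d(v')\geq d+i$ satisfies
\[
 \beta(v')\geq\kappa+g(d)+i\lambda>\bigl(A(v)+i\lambda-\varepsilon\bigr)+\log Z(v).
\]
Thus Theorem~\ref{thm: criterion} applies with $w=v$ and $j=d+i$. It yields an effective $\IQ$-divisor $D_i\sim_\IQ B$ with
\[
 v(D_i)\geq A(v)+i\lambda-2\varepsilon,\qquad\dim\Nklt(D_i)<d+i.
\]
Let $U_i=H^0(X,\ko_X(H)\otimes\kj(D_i))$. By \eqref{eq: multiplier}, every $s\in U_i$ has $v(s)\geq i(\lambda-2\varepsilon)>0$. By \eqref{eq: data} and Proposition~\ref{prop: AS}, the base locus of $U_i$ has dimension less than $d+i$.

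Choose general sections $s_i\in U_i$ in the order $i=N,N-1,\dots,1$. If the common zero locus of $s_{i+1},\dots,s_N$ has dimension at most $d+i$, then $s_i$ does not vanish identically on any of its components of dimension $d+i$. By descending induction, the common zero locus of $s_1,\dots,s_N$ has dimension at most $d$. It contains $W$ because $v(s_i)>0$, so $W$ is one of its irreducible components. Hence the $s_i$ generate an $\fm$-primary ideal at the generic point of $W$, and Proposition~\ref{prop: global}, applied with $\lambda-2\varepsilon$ in place of $\lambda$, gives \eqref{eq: goal}.
\end{proof}

\begin{rem}\label{rem: Miranda}
No bound of this kind holds for $B=mL$ with $m$ depending only on $n$. In Miranda's examples \cite[Example~5.2.1]{Laz04}, a polarised surface $(X,L)$ is fibred over $\IP^1$, with an integral fibre $F$ such that $L\cdot F=1$ and $\nu=\mult_xF$ is as large as we like. A section of $kmL$ vanishing to order $\lceil kt/\nu\rceil$ along $F$ has multiplicity at least $kt$ at $x$, and each order of vanishing along $F$ imposes at most $km+1$ conditions. Hence $Z(\ord_x)\leq m/\nu$, and $\beta(\ord_x)\to-\infty$ as $\nu\to\infty$.
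\end{rem}

\section{Proofs of the main results}
All three theorems come from one numerical condition, for different choices of $B$ and $H$.

\subsection{Reduction to an inequality}
We say that a line bundle $\mathcal L$ \emph{simultaneously generates $p_j$-jets} at distinct points $x_1,\dots,x_r$ if the map
\[
 H^0(X,\mathcal L)\longrightarrow\bigoplus_{j=1}^r\mathcal L\otimes\ko_X/\fm_{x_j}^{p_j+1}
\]
is surjective.

\begin{prop}\label{prop: jets}
Let $B$, $H$, $\theta$ and $\mu$ be as in Theorem~\ref{thm: estimate}, let $\gamma$ be given by \eqref{eq: gamma}, and let $M$ be an integral divisor such that $M-B$ is ample. If
\[
 \sum_{j=1}^r\Bigl(1+\frac{p_j}{n}\Bigr)^n<\frac{\gamma\mu}{e},
\]
then $K_X+M$ simultaneously generates $p_j$-jets at any distinct points $x_1,\dots,x_r$. In particular, $K_X+M$ is very ample if $(1+1/n)^n<\gamma\mu/e$.
\end{prop}
\begin{proof}
Consider the weight $w=\min_j\bigl(\frac{n}{n+p_j}\ord_{x_j}\bigr)$. By Lemma~\ref{lem: basic}$(ii)$ we have $Z(w)<\gamma\mu/e$. On the other hand, Theorem~\ref{thm: estimate} and \eqref{eq: increments} show that
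\[
 \beta(v)\geq g(1)+\log\gamma=n+\log\frac{\gamma\mu}{e}\qquad\text{whenever }d(v)\geq1.
\]
Hence \eqref{eq: gap} holds for $j=1$ and some $T>n$. Theorem~\ref{thm: criterion} with $T'=n$ gives an effective $\IQ$-divisor $D\sim_\IQ B$ such that $\Nklt(D)$ is finite and $\mult_{x_j}D\geq n+p_j$ for all $j$. By \eqref{eq: multiplier} for $v=\ord_{x_j}$ we have $\kj(D)\subset\fm_{x_j}^{p_j+1}$. As $\ko_X/\kj(D)$ has finite length, the first assertion follows from \eqref{eq: Nadel}.

For very ampleness we need first jets at one point and values at two points. The corresponding sums are $(1+1/n)^n$ and $2\leq(1+1/n)^n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: A}}\label{sec: proof A}
For $m\geq(n+2)^3$ put
\[
 B=K_X+(m-1)L,\quad H=2K_X+(m-1+c_n)L,\quad\theta=\frac12,\quad\mu=\frac{m-1-c_n}{2},
\]
and $M=K_X+mL+P$. The divisors $B$, $H$ and $M-B$ are ample, and both divisors in \eqref{eq: data} are zero. We have
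\[
 2\mu\geq n^3+\tfrac{11}{2}n^2+\tfrac{23}{2}n+5>n\bigl(n+\tfrac73\bigr)^2\quad\text{and}\quad2e<\bigl(\tfrac73\bigr)^2.
\]
Thus $(en/\mu)^{1/2}<7/(3n+7)$. In particular $\mu>en$, and
\begin{equation}\label{eq: gamma bound}
 \gamma>\Bigl(1+\frac{7}{3n}\Bigr)^{-n}>e^{-7/3}.
\end{equation}
If $n\geq4$, then $\mu>101>e^{13/3}$, so $\gamma\mu/e>e>(1+1/n)^n$.

For $n=1,2,3$ we have $\mu\geq23/2,\ 29,\ 58$ respectively. In each case $\mu>4en$, so $\gamma>2^{-n}$, and $\gamma\mu/e$ exceeds $2.1,\ 2.6,\ 2.6$ respectively. These numbers are larger than $(1+1/n)^n=2,\ 9/4,\ 64/27$. Hence $K_X+M$ is very ample for all $n$ by Proposition~\ref{prop: jets}.\qed

\subsection{Proof of Theorem \ref{thm: B}}
Keep the choices of Section~\ref{sec: proof A} and put $S=\sum_j(1+p_j/n)^n$. Since $(n+2)^3\geq c_n+1$, we have $\mu\geq30S>e^{10/3}S$. Together with \eqref{eq: gamma bound} this gives $\gamma\mu/e>S$, and Proposition~\ref{prop: jets} applies.\qed

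\subsection{Proof of Theorem \ref{thm: C}}
This time put
\[
 B=\delta K_X+(m-1)L,\quad H=2K_X+(m+n+c_n)L,\quad\theta=\frac\delta2,\quad\mu=\frac{m-n-c_n-2}{2}.
\]
Again $B$, $H$ and $M-B$ are ample. The first divisor in \eqref{eq: data} is $(1-\delta)K_X+(n+1)L$, which is nef, and the second is a non-negative multiple of $L$ because $\delta\leq1$.

Let $y=(2n)^{2/\delta}\geq4n^2$. Then $m\geq16ny$ and $n+c_n+2\leq6n^2\leq2y$, so $\mu\geq7ny$. It follows that $(en/\mu)^\theta<1/(2n)$ and $\gamma\geq1/2$. Thus $\gamma\mu/e\geq14/e>e$, and $K_X+M$ is very ample by Proposition~\ref{prop: jets}.\qed

\section{A remark on semi-log-canonical surfaces}\label{sec: slc}
By \cite{LR26}, Fujita's bound holds on a Gorenstein stable surface for the polarisation $L=K_X$. For other polarisations of semi-log-canonical surfaces there is no uniform bound with a single copy of $K_X$.

\begin{prop}
For every $r\geq3$ there are a projective Gorenstein semi-log-canonical surface $X$ and an ample line bundle $L$ on $X$ such that $K_X+mL$ is not very ample for any $1\leq m\leq r$.
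\end{prop}
\begin{proof}
On $\IP^1\times\IP^1$ with affine coordinates $(t,u)$, the curves $C_1=\{u=0\}$ and $C_2=\{u=t^r-1\}$ meet transversally in $r$ points. The linear system $|C_1+C_2|$ has dimension $3r+2$, and its non-integral members form a subset of dimension $\max(3r,2r+2)=3r$. Hence a general pencil containing $C_1+C_2$ has no other non-integral member. Blowing up its base points gives a smooth fibred surface $\bar X\to\IP^1$ with a fibre $\bar D=\Gamma_1+\Gamma_2\cong C_1+C_2$, all other fibres being integral. Let $E_i$ be an exceptional curve meeting $\Gamma_i$. Then $\bar L=E_1+E_2+3\bar D$ is ample by the Nakai criterion, and $\bar L\cdot\Gamma_i=1$.

Let $D$ be the seminormal curve obtained from $\IP^1$ by identifying all $r$-th roots of unity to one point $x$, and let $\zeta$ be a primitive $r$-th root of unity. The functions $t$ on $\Gamma_1$ and $\zeta t$ on $\Gamma_2$ define a finite morphism $\bar D\to D$. Let $\pi\colon\bar X\to X$ be the pinching of $\bar X$ along this morphism \cite{Fer03}. The surface $X$ has double normal crossings along $D\setminus\{x\}$, and at $x$ it is formally a cycle of $r$ planes, that is, a degenerate cusp. So $X$ is Gorenstein and semi-log-canonical, with $\pi^*K_X=K_{\bar X}+\bar D$.

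Both $\Pic^0(D)$ and $\Pic^0(\bar D)$ are isomorphic to $(\IC^*)^r/\IC^*$, and pull-back is given by $(z_j)\mapsto(z_j/z_{j+1})$, with indices modulo $r$. This map has finite kernel and is therefore surjective. Hence $\bar L|_{\bar D}$ is the pull-back of a line bundle of degree one on $D$, and patching gives a line bundle $L$ on $X$ with $\pi^*L=\bar L$. It is ample because $\pi$ is finite.

By adjunction, $K_X\cdot D=(K_{\bar X}+\bar D)\cdot\Gamma_1=r-2$. The sections of $(K_X+mL)|_D$ vanishing at $x$ thus form the space $H^0(\IP^1,\ko_{\IP^1}(m-2))$, of dimension $m-1$. The tangent space of $D$ at $x$ has dimension $r$, so $K_X+mL$ cannot be very ample for $m\leq r$.
\end{proof}

A second copy of $K_X$ removes this obstruction: for $2K_X+mL$ the corresponding space has dimension $r+m-3$, which is at least $r$ as soon as $m\geq3$.

\end{document}
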